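\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{eucal}
\usepackage{fullpage}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\bp}{\mathrm{bP}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Disc}{\mathcal{D}\mathrm{isc}}
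\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Kerv}{\mathrm{Kerv}}
\newcommand{\Mag}{\mathrm{Mag}}
\newcommand{\Man}{\mathcal{M}\mathrm{an}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\PSh}{\mathrm{PSh}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\Sym}{\mathrm{Sym}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{remarknonum}{Remark}
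\newtheorem{example}[thm]{Example}

\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

\begin{document}
\title{Classification of simply-connected manifolds by framed configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when two closed simply-connected smooth manifolds of dimension $d\geq 5$ have equivalent $\Disc$-presheaves. For $d\not\equiv 3\pmod 4$ this happens precisely when they are diffeomorphic. For $d\equiv 3\pmod 4$ it happens precisely when they differ by a homotopy sphere which bounds a parallelizable manifold. In both cases the framed configuration spaces of $\leq 3$ points already give the full answer. In particular, embedding calculus detects every exotic Kervaire sphere, while it does not detect the Milnor spheres even in the limit of the tower. The Kervaire invariant is extracted from the stable cohomotopy of the symmetric square.
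\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Framed configuration spaces}

A smooth $d$-manifold $M$ defines a presheaf $E_M=\Emb(-,M)$ on the $\infty$-category $\Disc_d$ of finite disjoint unions of copies of $\bR^d$ and smooth embeddings. Its values are the framed configuration spaces of $M$, and its structure maps forget and split points. We write $E_M^{\leq k}$ for its restriction to unions of at most $k$ discs and set $E_M^{\leq\infty}=E_M$. Two families of manifold invariants factor through this presheaf: factorization homology with arbitrary coefficients \cite{AF}, and the stages
\[T_k\Emb(M,N)\cong \Map(E_M^{\leq k},E_N^{\leq k})\]
of the embedding calculus tower \cite{BW13}. The basic question about all of them is how close $E_M$ comes to determining $M$, see \cite{KnK,KK,KKM}.

An equivalence $E_M^{\leq k}\cong E_N^{\leq k}$ has an underlying homotopy equivalence $f\colon M\rightarrow N$, so one may go through the classical obstructions to $f$ being homotopic to a diffeomorphism. The first is the Whitehead torsion. Naef and Safronov \cite{NS} proved that its Dennis trace vanishes if $k\geq 2$. They extract it from the pushout square
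\begin{equation}\label{eq:square}
\vcenter{\xymatrix{
\UT M \ar[r] \ar[d] & \FM_2(M) \ar[d] \\
M \ar^-{\Delta}[r] & M\times M,
}}
\end{equation}
where $\FM_2(M)$ is the real oriented blowup of the diagonal and $\UT M$ is the unit tangent bundle. The second obstruction is the normal invariant. Krannich, Kupers and Mezher \cite{KKM} adapted the construction of \cite{NS} to prove that $f$ preserves the stable collapse map if $k\geq 2$, so the normal invariant vanishes.

The last obstruction is the surgery obstruction of a normal cobordism from $f$ to the identity. For simply-connected manifolds it lies in
\[L_{d+1}(\Z)\cong\begin{cases}0 & d\text{ even},\\ \Z/2 & d\equiv 1\pmod 4,\\ \Z & d\equiv 3\pmod 4,\end{cases}\]
and is given by the Kervaire invariant or by the signature. It is responsible for the group $\bp_{d+1}$ of homotopy spheres which bound parallelizable manifolds \cite{KM}. This group is generated by the \emph{Kervaire sphere} for $d\equiv 1\pmod 4$ and by the \emph{Milnor sphere} for $d\equiv 3\pmod 4$. It is shown in \cite{KKM} that no finite truncation detects the Milnor sphere. Two questions are left open there \cite[Questions 1.1 and 1.2]{KKM}: whether some truncation detects the Kervaire sphere, and which elements of $\bp_{d+1}$ are detected by the untruncated presheaf.

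\subsection*{Classification}

The two kinds of spheres turn out to behave in opposite ways. This leads to a complete classification in the simply-connected case.

\begin{maintheorem}[Theorem \ref{thm:classification}]\label{main:classification}
Let $M$ and $N$ be closed simply-connected smooth manifolds of dimension $d\geq 5$, and let $3\leq k\leq\infty$.
\begin{enumerate}
\item Suppose $d\not\equiv 3\pmod 4$. Then $E_M^{\leq k}\cong E_N^{\leq k}$ if, and only if, $M$ and $N$ are diffeomorphic. Moreover, a homotopy equivalence $M\rightarrow N$ extends to these presheaves if, and only if, it is homotopic to a diffeomorphism.
\item Suppose $d\equiv 3\pmod 4$. Then $E_M^{\leq k}\cong E_N^{\leq k}$ if, and only if, $M$ is diffeomorphic to $N\#\Sigma$ for some $\Sigma\in\bp_{d+1}$.
\end{enumerate}
\end{maintheorem}

The answer does not depend on $k$. So, for these manifolds the framed configuration spaces of at most three points determine the whole presheaf up to equivalence.

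\begin{maincorollary}
Let $\Sigma$ be an exotic sphere of dimension $d\geq 5$. If $d\equiv 3\pmod 4$ and $\Sigma\in\bp_{d+1}$, then $E_\Sigma\cong E_{S^d}$. In all other cases $E_\Sigma^{\leq 3}\not\cong E_{S^d}^{\leq 3}$.
\end{maincorollary}

The Kervaire sphere is exotic in all dimensions $d\equiv 1\pmod 4$, $d\geq 5$, outside of $\{5,13,29,61,125\}$ \cite{Br69,HHR}, so it is detected in all these dimensions. On the other hand, every exotic $7$-sphere has the same factorization homology as $S^7$ with coefficients in any $\Disc_7$-algebra.

\begin{remarknonum}
For even $d$, and for $d\equiv 3\pmod 4$ with $k$ finite, Theorem \ref{main:classification} follows from \cite{KKM} and surgery theory, and it also holds for $k=2$. The new cases are $d\equiv 1\pmod 4$ for every $k\geq 3$, and $d\equiv 3\pmod 4$ for $k=\infty$. We do not know whether two points suffice when $d\equiv 1\pmod 4$.
\end{remarknonum}

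\subsection*{The Kervaire invariant and the symmetric square}

The result behind the first half of Theorem \ref{main:classification} needs no assumption on the fundamental group or on orientability.

\begin{maintheorem}[Theorem \ref{thm:kervaire}]\label{main:kervaire}
Let $f\colon M\rightarrow N$ be a homotopy equivalence of closed connected manifolds of odd dimension $d\geq 5$ which extends to an equivalence $E_M^{\leq 3}\cong E_N^{\leq 3}$. Then there is a normal cobordism from $f$ to $\id_N$ whose Kervaire invariant vanishes.
\end{maintheorem}

For instance, it follows that $E_M^{\leq 3}$ is a complete diffeomorphism invariant of closed non-orientable manifolds with fundamental group $\Z/2$ in every dimension $d\geq 5$, see Example \ref{ex:groups}.

The proof uses the symmetry of \eqref{eq:square} which exchanges the two points. The quotient $\FM_2(M)/C_2$ is a compact $2d$-manifold whose boundary is the projective bundle $\bP(\T M)$. Collapsing the fibers of this bundle gives the symmetric square $\Sym^2M$. We show in Theorem \ref{thm:unit} that an equivalence of $3$-truncated presheaves induces an isomorphism of the stable cohomotopy groups of the symmetric squares which preserves the unit. By the Pontryagin--Thom construction this has the following geometric meaning: there is a normal cobordism $F$ from $f$ to $\id_N$ whose pullback to $\bP(\T N)$ extends over $\FM_2(N)/C_2$. So, the pullback of $F$ has Kervaire invariant zero. But for odd $d$ the fiber $\RP^{d-1}$ has Euler characteristic one, and the pullback does not change the Kervaire invariant.

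\subsection*{Milnor spheres}

The second half of Theorem \ref{main:classification} rests on the following statement.

\begin{maintheorem}[Theorem \ref{thm:milnor}]\label{main:milnor}
Let $M$ be a connected oriented manifold of dimension $d\equiv 3\pmod 4$, $d\geq 7$, and let $\Sigma\in\bp_{d+1}$. Then $E_{M\#\Sigma}\cong E_M$.
\end{maintheorem}

For finite truncations the argument of \cite{KKM} runs as follows. The sphere $\Sigma$ defines a mapping class of $W=\#^g(S^n\times S^n)$, where $d=2n+1$. This class dies in every finite quotient of the mapping class group, while the groups $\pi_0\Aut(E_W^{\leq k})$ are residually finite \cite{Mezher}. For $k=\infty$ there remains an obstruction in a $\lim^1$ group, and the difficulty in controlling it comes from the Pontryagin class of degree $2n+2$. We equip $W$ with a trivialization of a multiple of the Hirzebruch class in that degree. With this structure the $\lim^1$ group vanishes. The mapping class group gets replaced by an extension with virtually infinite cyclic kernel, which we handle by a theorem of Deligne \cite{Deligne}.

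Let us list the other sources of the methods:
\begin{itemize}
\item Knudsen and Kupers \cite{KnK} showed that embedding calculus detects certain exotic spheres outside $\bp_{d+1}$, and that it does not detect exotic smooth structures on simply-connected $4$-manifolds. We use their isotopy extension theorem.
\item The ring structure on the Thom spectrum $M^{-\T M}$ was studied by Cohen \cite{Cohen}. Theorem \ref{thm:unit} may be viewed as a multiplicative refinement of the naturality of Atiyah duality proved in \cite{KKM}, where a relation between $\Disc$-presheaves and $L$-theory is also sketched.
\item Deligne's theorem was applied to high-dimensional mapping class groups by Krannich and Randal-Williams \cite{KRW}. The use of the graph complexes of \cite{FTW} to study the tower of automorphism spaces of truncated little discs operads follows Krannich and Kupers \cite{KK}.
\end{itemize}

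\section{Functors of finite degree}

In this section we describe a class of invariants of manifolds which only depend on a truncated $\Disc$-presheaf.

\subsection{Categorical background}

We work with $\infty$-categories, so all limits, colimits and fibers are homotopy ones. We write $\cS$ for spaces, $\Sp$ for spectra, $\bS$ for the sphere spectrum and $\otimes$ for the smash product. Manifolds are smooth. Let $\Man_d$ be the $\infty$-category whose objects are interiors of compact $d$-manifolds and whose morphisms are embeddings. Let $\Disc_d^{\leq k}\subset\Man_d$ be the full subcategory on disjoint unions of at most $k$ copies of $\bR^d$.

The category of elements of $E_M^{\leq k}$ is $(\Disc_d^{\leq k})_{/M}$. So, an equivalence $\varphi\colon E_M^{\leq k}\rightarrow E_N^{\leq k}$ identifies $(\Disc_d^{\leq k})_{/M}$ and $(\Disc_d^{\leq k})_{/N}$ over $\Disc_d^{\leq k}$. We denote both by $\cD$. Then $M$ and $N$ are two cocones under the same diagram $\cD\rightarrow\Man_d$.

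\begin{defn}
A functor $F\colon\Man_d\rightarrow\cC$ has \defterm{degree $\leq k$} if it is left Kan extended from $\Disc_d^{\leq k}$. In this case $F(M)$ and $F(N)$ are both colimits of $F|_\cD$, and we denote by
\[\varphi_F\colon F(M)\longrightarrow F(N)\]
the unique equivalence of cocones.
\end{defn}

A functor of degree $\leq k$ has degree $\leq k+1$. The uniqueness of $\varphi_F$ gives the following statement.

\begin{lm}\label{lm:composite}
Let $F\colon\Man_d\rightarrow\cC$ and $H\colon\cC\rightarrow\cC'$ be functors. If both $F$ and $HF$ have degree $\leq k$, then $H(\varphi_F)\cong\varphi_{HF}$.
\end{lm}

Note that $H$ is not required to preserve colimits.

Functors of degree $\leq k$ with values in $\cS$ or $\Sp$ are closed under colimits. They include the functors corepresented by objects of $\Disc_d^{\leq k}$. Taking orbits for $\rO(d)$ and $\rO(d)\wr C_2$, we see that $M\mapsto M\in\cS$ has degree $\leq 1$ and that the unordered configuration space $M\mapsto\Conf_2(M)/C_2$ has degree $\leq 2$. The same is true for their lifts to $\cS_{/\rB\rO(d)}$ and $\cS_{/\rB\rO(2d)}$ given by the tangent bundles, and hence for the Thom spectra of the negative tangent bundles. The map $f\colon M\rightarrow N$ induced by $\varphi$ is its \defterm{underlying homotopy equivalence}.

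Let $\Fr(M)$ be the frame bundle of $M$.

\begin{lm}\label{lm:products}
A smash product of $k$ functors of the form $M\mapsto(\Sigma^\infty_+\Fr(M)\otimes Y)_{h\rO(d)}$, where $Y$ is a spectrum with an $\rO(d)$-action, has degree $\leq k$.
\end{lm}
\begin{proof}
It is enough to treat the functor $M\mapsto\Fr(M)^k$. Let $\{U_i\}$ be an open cover of a manifold $M$ such that every set of at most $k$ points lies in some $U_i$. Then $\{\Fr(U_i)^k\}$ is an open cover of $\Fr(M)^k$, and $U\mapsto\Fr(U)^k$ preserves intersections. So, the functor satisfies codescent for such covers. By \cite[Theorem 1.2]{BW13}, applied to the presheaves $\Map(\Fr(-)^k,X)$ for $X\in\cS$, it has degree $\leq k$.
\end{proof}

\subsection{Compactly supported cohomotopy}\label{sect:atiyah}

Let $Y$ be a locally compact space whose one-point compactification $Y^+$ is a finite complex. We denote by $\Gamma_c(Y)$ the Spanier--Whitehead dual of $\Sigma^\infty Y^+$. It is covariant for open embeddings and contravariant for proper maps, and $\Gamma_c(Y\times Y')\cong\Gamma_c(Y)\otimes\Gamma_c(Y')$. If $Y$ is compact, then $\Gamma_c(Y)=\bS^Y$, and the pullback along $Y\rightarrow\pt$ gives an element $1\in\pi_0\Gamma_c(Y)$.

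For a manifold $Y$, possibly with boundary, Atiyah duality \cite{Atiyah} is an equivalence
\begin{equation}\label{eq:atiyah}
Y^{-\T Y}/(\partial Y)^{-\T Y}\xrightarrow{\ \sim\ }\Gamma_c(Y).
\end{equation}
We use its description by the Pontryagin--Thom construction. The source is the bordism spectrum of maps $z\colon(Z,\partial Z)\rightarrow(Y,\partial Y)$ from compact manifolds with a stable isomorphism $\T Z\cong z^*\T Y$. A lift of $z$ to a neat embedding $Z\subset Y\times\bR^m$ has a framed normal bundle. Collapsing onto a tubular neighborhood gives a map from $Y^+\wedge S^m$ to a sphere, and performing this in families gives \eqref{eq:atiyah}. By construction:
\begin{itemize}
\item It is natural for open embeddings.
\item It takes the boundary map $Z\mapsto\partial Z$ to the restriction $\Gamma_c(Y)\rightarrow\Gamma_c(\partial Y)$.
\item For a smooth bundle $p\colon Y'\rightarrow Y$ with closed fibers it takes the transfer $Z\mapsto Z\times_YY'$ to the pullback $p^*\colon\Gamma_c(Y)\rightarrow\Gamma_c(Y')$.
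\end{itemize}
In particular, $M\mapsto\Gamma_c(M)\cong M^{-\T M}$ is a functor of the form considered in Lemma \ref{lm:products}, and so is $M\mapsto\Sigma^\infty_+M$.

\section{The symmetric square}

The goal of this section is to show that the unit in the stable cohomotopy of the symmetric square of a closed manifold is determined by the $3$-truncated presheaf.

\subsection{Cohomotopy of the symmetric square}

Let $\Sym^2M$ be the strict quotient $(M\times M)/C_2$. The group $C_2$ acts freely on $\FM_2(M)$. The quotient
\[Q(M)=\FM_2(M)/C_2\]
is a $2d$-manifold with interior $\Conf_2(M)/C_2$ and boundary $\bP(\T M)$. The maps in \eqref{eq:square} are proper, the horizontal ones are closed embeddings, and the right vertical map is a homeomorphism between their complements. So, $\Gamma_c$ takes both \eqref{eq:square} and its strict quotient by $C_2$ to Cartesian squares. In particular,
\begin{equation}\label{eq:symsquare}
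\Gamma_c(\Sym^2M)\cong\Gamma_c(M)\times_{\Gamma_c(\bP(\T M))}\Gamma_c(Q(M))
\end{equation}
naturally in $M\in\Man_d$.

\begin{lm}\label{lm:symdegree}
The functor $M\mapsto\Gamma_c(\Sym^2M)$ has degree $\leq 2$.
\end{lm}
\begin{proof}
There is a natural cofiber sequence $\Gamma_c(\Conf_2(M)/C_2)\rightarrow\Gamma_c(\Sym^2M)\rightarrow\Gamma_c(M)$. By \eqref{eq:atiyah} the outer terms are Thom spectra of negative tangent bundles, which have degree $\leq 2$.
\end{proof}

We will express $\Gamma_c(\Sym^2M)$ in terms of the cup product on $\Gamma_c(M)$. Write $D_2A=(A\otimes A)_{hC_2}$.

\begin{defn}
A \defterm{commutative magma} is a spectrum $A$ with a map $D_2A\rightarrow A$. We denote by $\Mag$ the $\infty$-category of commutative magmas, i.e.\ of algebras over the endofunctor $D_2$.
\end{defn}

The mapping space $\Map_\Mag(A,A')$ is the equalizer of the two evident maps
\begin{equation}\label{eq:equalizer}
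\Map(A,A')\rightrightarrows\Map(D_2A,A').
\end{equation}
Limits in $\Mag$ are computed on underlying spectra. A cocone in $\Mag$ is a colimit if it is a colimit of spectra and remains one after applying $D_2$.

Restriction to the diagonal makes $\Gamma_c(M)$ a commutative magma, naturally in $M\in\Man_d$. By Lemma \ref{lm:products} the resulting functor $\Gamma_c\colon\Man_d\rightarrow\Mag$ has degree $\leq 2$. Define $\cP\colon\Mag\rightarrow\Sp$ by
\[\cP(A)=A\times_{A^{hC_2}}(A\otimes A)^{hC_2},\]
where $C_2$ acts trivially on $A$ and the second map is induced by the product. Note that $\cP(\bS)\cong\bS$.

\begin{lm}\label{lm:magmasquare}
The pullbacks along $M\rightarrow\Sym^2M\leftarrow M\times M$ define a natural equivalence
\[\Gamma_c(\Sym^2M)\cong\cP(\Gamma_c(M)).\]
If $M$ is closed, it sends $1$ to the image of $1\in\pi_0\cP(\bS)$ under the map of commutative magmas $\bS\rightarrow\Gamma_c(M)$ induced by $M\rightarrow\pt$.
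\end{lm}
\begin{proof}
Apply $\Gamma_c$ to \eqref{eq:square} and take $C_2$-fixed points. Since the action on the top row is free, we get
\[(\Gamma_c(M)\otimes\Gamma_c(M))^{hC_2}\cong\Gamma_c(M)^{hC_2}\times_{\Gamma_c(\bP(\T M))}\Gamma_c(Q(M)).\]
Its base change along $\Gamma_c(M)\rightarrow\Gamma_c(M)^{hC_2}$ is the right-hand side of \eqref{eq:symsquare}. The last claim holds because the comparison map is also natural for the proper map $M\rightarrow\pt$.
\end{proof}

\subsection{Invariance of the unit}

\begin{thm}\label{thm:unit}
Let $M$ and $N$ be closed $d$-manifolds and $\varphi\colon E_M^{\leq 3}\rightarrow E_N^{\leq 3}$ an equivalence. Then the induced equivalence $\Gamma_c(\Sym^2M)\rightarrow\Gamma_c(\Sym^2N)$ sends $1$ to $1$ on $\pi_0$.
\end{thm}
\begin{proof}
Let $f\colon M\rightarrow N$ be the underlying homotopy equivalence and $\varphi_\Gamma\colon\Gamma_c(M)\rightarrow\Gamma_c(N)$ the induced equivalence of commutative magmas. We first show that $\varphi_\Gamma$ is inverse to $f^*$ in $\Mag$.

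For $A\in\Mag$ and $X\in\cS$ let
\[\Phi(A,X)=\Map(X,\Map_\Mag(A,\bS))\cong\Map_\Mag(A,\bS^X).\]
This is contravariant in both variables. By \eqref{eq:equalizer} it is naturally the equalizer of two maps
\[\Map(A\otimes\Sigma^\infty_+X,\bS)\rightrightarrows\Map(D_2A\otimes\Sigma^\infty_+X,\bS).\]
By Lemma \ref{lm:products} the functors $U\mapsto\Gamma_c(U)\otimes\Sigma^\infty_+U$ and $U\mapsto D_2\Gamma_c(U)\otimes\Sigma^\infty_+U$ have degree $\leq 3$. Therefore,
\begin{equation}\label{eq:philimit}
\Phi(\Gamma_c(M),M)\xrightarrow{\ \sim\ }\lim_{U\in\cD^{\mathrm{op}}}\Phi(\Gamma_c(U),U).
\end{equation}

For $U\in\Man_d$ restriction to the points of $U$ defines an element $\epsilon_U\in\Phi(\Gamma_c(U),U)$. For an embedding $e\colon U\rightarrow U'$ the collapse map $U'^+\rightarrow U^+$ sends $e(x)$ to $x$, so these elements form a compatible family over $\Man_d$. The pair $(\varphi_\Gamma,f)$ is a map of cocones under $\cD$. Hence $\epsilon_M$ and the pullback of $\epsilon_N$ along $(\varphi_\Gamma,f)$ have the same image under \eqref{eq:philimit}, namely the family $(\epsilon_U)_{U\in\cD}$. This gives a homotopy
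\[\epsilon_M\sim f^*\circ\epsilon_N\circ\varphi_\Gamma\]
of maps $\Gamma_c(M)\rightarrow\bS^M$ in $\Mag$. Since $M$ and $N$ are closed, $\epsilon_M$ and $\epsilon_N$ are the identity maps. So, $\varphi_\Gamma$ is inverse to $f^*$.

It follows that $\varphi_\Gamma$ commutes in $\Mag$ with the maps from $\bS$ induced by the projections to the point. By Lemma \ref{lm:magmasquare} the map $\cP(\varphi_\Gamma)$ sends $1$ to $1$. By Lemmas \ref{lm:composite} and \ref{lm:symdegree} this map is the equivalence in the statement.
\end{proof}

\begin{remark}
With four points there is a shorter proof. The product on $\Gamma_c(\Sym^2M)$ is a natural transformation between functors of degree $\leq 4$. So, an equivalence of $4$-truncated presheaves induces a multiplicative bijection on $\pi_0$, and such a bijection preserves the unit.
\end{remark}

\section{The Kervaire invariant}

In this section we translate Theorem \ref{thm:unit} into a statement about normal cobordisms and prove Theorem \ref{main:kervaire}.

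\subsection{Bordism of symmetric squares}

Let $X$ be a space with a $d$-dimensional vector bundle $T$. Its projective bundle $p\colon\bP(T)\rightarrow X$ carries the $2d$-dimensional vector bundle $p^*T\oplus\T_p\oplus\bR$, where $\T_p$ is the vertical tangent bundle. This defines a colimit-preserving functor $\bP\colon\cS_{/\rB\rO(d)}\rightarrow\cS_{/\rB\rO(2d)}$.

\begin{defn}
A \defterm{two-point datum} $\cX$ consists of objects $(X,T)\in\cS_{/\rB\rO(d)}$ and $(Q,\tau)\in\cS_{/\rB\rO(2d)}$ together with a morphism $\bP(T)\rightarrow Q$ in $\cS_{/\rB\rO(2d)}$. Its \defterm{bordism spectrum} $\Bord(\cX)$ is the pullback of
\[X^{-T}\longrightarrow\Sigma\,\bP(T)^{-\tau}\longleftarrow Q^{-\tau}/\bP(T)^{-\tau},\]
where the first map is the transfer along $p$ and the second is the boundary map.
\end{defn}

By transversality $\pi_0\Bord(\cX)$ is the bordism group of the following objects:
\begin{itemize}
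\item A closed $d$-manifold $Z$ with a map $z\colon Z\rightarrow X$ and a stable isomorphism $\T Z\cong z^*T$.
\item A compact $2d$-manifold $Y$ with a map $y\colon Y\rightarrow Q$ and a stable isomorphism $\T Y\cong y^*\tau$.
\item An identification $\partial Y\cong\bP(z^*T)$ compatible with the maps to $Q$ and with the bundle data.
\end{itemize}

A manifold $M$ gives a two-point datum $\cX(M)$, formed by $M$ and $Q(M)$ with their tangent bundles. Indeed, the restriction of $\T Q(M)$ to the boundary has a natural filtration whose quotients are $\T_p$, $p^*\T M$ and an oriented line bundle, and the space of splittings is contractible. If $M$ is closed, the identity maps of $M$ and $Q(M)$ define the \defterm{fundamental class} $[M]\in\pi_0\Bord(\cX(M))$.

Since $\bP$ preserves colimits, colimits of two-point data are computed on $X$ and $Q$ separately. So, $M\mapsto\cX(M)$ has degree $\leq 2$. In particular, an equivalence $\varphi\colon E_M^{\leq 3}\rightarrow E_N^{\leq 3}$ induces an equivalence $\varphi_\cX$. It consists of the map $f$ with an isomorphism $\T M\cong f^*\T N$, and of a tangential homotopy equivalence of pairs
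\[f_2\colon(Q(M),\bP(\T M))\longrightarrow(Q(N),\bP(\T N))\]
which restricts on the boundary to the induced map of projective bundles.

\begin{prop}\label{prop:fundamental}
Let $M$ and $N$ be closed and $\varphi\colon E_M^{\leq 3}\rightarrow E_N^{\leq 3}$ an equivalence. Then $\Bord(\varphi_\cX)$ sends $[M]$ to $[N]$.
\end{prop}
\begin{proof}
Apply \eqref{eq:atiyah} to $M$, $\bP(\T M)$ and $Q(M)$. By the properties listed in Section \ref{sect:atiyah} and by \eqref{eq:symsquare} we obtain an equivalence
\[\Bord(\cX(M))\cong\Gamma_c(\Sym^2M)\]
which is natural in $M\in\Man_d$. For the identity maps of a closed manifold $M$ and of $Q(M)$ we may take $m=0$ in the Pontryagin--Thom construction. All collapse maps are then constant at the non-basepoint of $S^0$, so $[M]$ corresponds to $1$. By Lemmas \ref{lm:composite} and \ref{lm:symdegree} the map $\Bord(\varphi_\cX)$ corresponds to the map in Theorem \ref{thm:unit}, which sends $1$ to $1$.
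\end{proof}

\subsection{Projective bundles}

By a \defterm{surgery problem} we mean a degree one normal map $g\colon(Z,\partial Z)\rightarrow(X,\partial X)$ from a compact manifold to a finite Poincar\'e pair which is a homotopy equivalence on the boundary. We do not assume that $X$ is orientable. In even dimensions it has a Kervaire invariant $\Kerv(g)\in\Z/2$, the Arf invariant of the quadratic form on the surgery kernel with $\Z/2$ coefficients. We use the following classical facts.
\begin{enumerate}
\item $\Kerv(g)$ is invariant under bordisms of surgery problems. In particular, it vanishes if $g$ is one face of a normal map of triads whose other face is a homotopy equivalence \cite[Chapter III]{Browder}.
\item For a closed even-dimensional manifold $P$ we have $\Kerv(g\times\id_P)=\chi(P)\Kerv(g)$. This is Sullivan's product formula, see \cite{RS} and \cite[Chapter III]{Browder}.
\item Let $K$ be a connected CW complex with finite $2$-skeleton and an orientation character $w$. In dimensions $m\geq 6$ the surgery obstruction identifies the bordism group of surgery problems with a reference map to $(K,w)$ with $L^h_m(\Z[\pi_1K],w)$ \cite[Chapters 9 and 17D]{Wall}.
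\item For $w$ nontrivial the group $L_m(\Z[\Z/2],w)$ vanishes for odd $m$, and $\Kerv$ identifies it with $\Z/2$ for even $m$ \cite[Theorem 13A.1]{Wall}. Decorations play no role since $\mathrm{Wh}(\Z/2)=0$.
\end{enumerate}

Given a vector bundle $\xi$ over $X$, we denote by $\bP(g,\xi)\colon\bP(g^*\xi)\rightarrow\bP(\xi)$ the surgery problem obtained from $g$ by pullback.

\begin{lm}\label{lm:transfer}
Let $d\geq 5$ be odd, $g$ a surgery problem of dimension $d+1$ with target $X$, and $\xi$ a $d$-dimensional vector bundle over $X$ with $w_1(\xi)=w_1(X)$. Then $\Kerv(\bP(g,\xi))=\Kerv(g)$.
\end{lm}
\begin{proof}
By (1) both sides are homomorphisms on the bordism group of surgery problems with a reference map to $(\rB\rO(d),w_1)$. By (3) and (4) this group is $\Z/2$, detected by $\Kerv(g)$. So, it is enough to check one example with $\Kerv(g)=1$. Take any such $g$ and let $\xi=\ell^{\oplus d}$, where $\ell$ is the orientation line bundle of $X$. Since $d$ is odd, $w_1(\xi)=w_1(X)$. We have $\bP(g,\xi)=g\times\id_{\RP^{d-1}}$ and $\chi(\RP^{d-1})=1$, so the claim follows from (2).
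\end{proof}

\begin{thm}\label{thm:kervaire}
Let $M$ and $N$ be closed connected manifolds of dimension $d\geq 5$, and let $f\colon M\rightarrow N$ be the underlying homotopy equivalence of an equivalence $E_M^{\leq 3}\cong E_N^{\leq 3}$. Then there is a normal cobordism $F\colon Z\rightarrow N\times[0,1]$ from $f$ to $\id_N$. If $d$ is odd, it may be chosen so that $\Kerv(F)=0$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:fundamental} the pair $(f,f_2)$ and the pair of identity maps define the same element of $\pi_0\Bord(\cX(N))$. A bordism between them consists of a normal cobordism $F\colon Z\rightarrow N\times[0,1]$ from $f$ to $\id_N$ and a normal map
\[Y\longrightarrow Q(N)\times[0,1]\]
from a compact $(2d+1)$-manifold with corners. The restriction of the latter to the boundary is
\[f_2\cup\bP(F,\T N)\cup\id\colon\ Q(M)\cup\bP(F^*\T N)\cup Q(N)\longrightarrow\partial(Q(N)\times[0,1]).\]
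Both normal maps have degree one since they restrict to the identity at one end. The maps $f_2$ and $\id$ are homotopy equivalences of pairs, so $\Kerv(\bP(F,\T N))=0$ by (1). If $d$ is odd, Lemma \ref{lm:transfer} gives $\Kerv(F)=0$.
\end{proof}

\section{Milnor spheres}

The goal of this section is to prove Theorem \ref{main:milnor}. Fix an odd integer $n\geq 3$ and an integer $g\geq 2$. Let
\[W=\#^g(S^n\times S^n),\qquad G=\pi_0\Diff^+(W).\]
Let $D\subset W$ be a closed $2n$-disc with complement $W^\circ$. Extension by the identity gives a homomorphism from the finite group $\Theta_{2n+1}\cong\pi_0\Diff_\partial(D)$ of homotopy spheres to $G$.

The \defterm{finite residual} $\fr(H)$ of a group $H$ is the intersection of its subgroups of finite index. So, $H$ is residually finite if $\fr(H)$ is trivial. Homomorphisms map finite residuals into finite residuals, and a subgroup of finite index has the same finite residual as the ambient group. The quotient of a residually finite group by a finite normal subgroup is residually finite. Applying this to $H/\fr(H)$, we see that a surjection $H\rightarrow H'$ with finite kernel maps $\fr(H)$ \emph{onto} $\fr(H')$.

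We will use the following two results.

\begin{thm}[{\cite[Theorems 2.2 and 2.3]{KKM}}]\label{thm:KKM}\leavevmode
\begin{enumerate}
\item Let $M_0$ and $M_1$ be manifolds with boundary and $\psi_0,\psi_1\colon\partial M_0\rightarrow\partial M_1$ diffeomorphisms which induce homotopic maps $E_{\partial M_0}\rightarrow E_{\partial M_1}$. Then $E_{M_0\cup_{\psi_0}M_1}\cong E_{M_0\cup_{\psi_1}M_1}$.
\item The group $\fr(G)$ is the image of $\bp_{2n+2}\subset\Theta_{2n+1}$.
\end{enumerate}
\end{thm}

So, our task is to show that $\fr(G)$ maps trivially to $\pi_0\Aut(E_W)$.

\subsection{A tangential structure}

Let $\lambda\in\rH^{2n+2}(\rB\SO(2n);\Z)$ be a class which is rationally a nonzero multiple of the Hirzebruch class $L_{(n+1)/2}$. Let $\kappa\in\rH^2(\rB\Diff^+(W);\Z)$ be the fiber integral of $\lambda$ evaluated on the vertical tangent bundle of the universal bundle. Let $c\in\rH^2(\Sp_{2g}(\Z);\Z)$ be the class of the central extension obtained from the universal cover of $\Sp_{2g}(\bR)$. By the signature theorem for families \cite{AtiyahSignature} the class $\kappa$ is rationally a nonzero multiple of the pullback of $c$ along the action on $\rH_n(W)$. The group $G$ is finitely generated \cite{Kreck}, so a class in $\rH^2(\rB\Diff^+(W);\Z)$ which vanishes rationally has finite order. Replacing $\lambda$ by a multiple, we may therefore assume that $\kappa=qc$ for an integer $q\neq 0$.

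Let $B$ be the fiber of $\lambda\colon\rB\Spin(2n)\rightarrow K(\Z,2n+2)$ and $\theta\colon B\rightarrow\rB\rO(2n)$ the natural map. The space $B$ is $3$-connected and has finitely generated homotopy groups. The group $\pi_{2n+1}\rB\Spin(2n)$ is finite and $\pi_{2n+2}\rB\Spin(2n)$ has rank one. The class $\lambda$ is nonzero on the latter, because the coefficient of $p_i$ in $L_i$ is nonzero. Hence
\begin{equation}\label{eq:Bfinite}
\pi_{2n+1}B\text{ and }\pi_{2n+2}B\text{ are finite.}
\end{equation}

For a $2n$-manifold $U$ let $\Str(U)$ be the space of lifts of its tangent bundle along $\theta$. The space of such lifts on $W$ compatible with the orientation is equivalent to $\rB\Z/2\times\Map(W,K(\Z,2n+1))$. It is connected with fundamental group $\Z/2\times\Z$. Fix a point in it and let
\[G^\theta=\pi_1\left(\Str(W)_{h\Diff(W)}\right)\]
be the mapping class group of $W$ as a $\theta$-manifold. Forgetting the spin structure gives a surjection with finite kernel from $G^\theta$ to the central extension of $G$ by $\Z$ with class $\kappa=qc$. In particular, $G^\theta\rightarrow G$ is surjective. Its kernel $K$ contains $\Z=\rH^{2n}(W)$ as a subgroup of finite index.

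\begin{prop}\label{prop:residual}
The homomorphism $G^\theta\rightarrow G$ maps $\fr(G^\theta)$ onto $\fr(G)$.
\end{prop}
\begin{proof}
By \cite{Kreck} the image $\Pi$ of $G$ in $\Sp_{2g}(\Z)$ has finite index and contains $-1$. Moreover, the quotient of $G$ by a finite normal subgroup is an extension of $\Pi$ by a lattice $V$, which is either zero or $\rH^n(W)$. The central element $-1$ acts on $V$ by $-1$, so $\rH^2(\Pi;V)$ is annihilated by $2$. The extension therefore embeds with finite index into $\frac{1}{2}V\rtimes\Pi$. Intersecting it with $\Pi$, we find a subgroup $G'\subset G$ which maps with finite kernel onto a subgroup of finite index in $\Sp_{2g}(\Z)$.

Let $H\subset G^\theta$ be the preimage of $G'$, and let $S_q$ be the central extension of $\Sp_{2g}(\Z)$ with class $qc$. Then $H$ maps with finite kernel onto a subgroup of finite index in $S_q$. Deligne's theorem \cite{Deligne} states that $\fr(S_1)$ contains $2\Z$. Since $S_1\subset S_q$, the group $\fr(S_q)$ contains a nonzero element of the central subgroup $\Z$. This element lifts to $\fr(H)\subset\fr(G^\theta)$. A power of the lift lies in $K$ and has infinite order. So, $K'=K\cap\fr(G^\theta)$ has finite index in $K$. The claim follows since $\fr(G^\theta/K')=\fr(G^\theta)/K'$ and $G^\theta/K'\rightarrow G$ is a surjection with finite kernel.
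\end{proof}

\subsection{Finite stages}

View $\Str$ as a presheaf on $\Disc_{2n}^{\leq k}$, where $1\leq k\leq\infty$. As $\Str$ satisfies descent for open covers, a $\theta$-structure on $U$ is the same as a map $E_U^{\leq k}\rightarrow\Str$. For $\theta$-manifolds $U$ and $U'$ let $T_k\Emb^\theta(U,U')$ be the mapping space in $\PSh(\Disc_{2n}^{\leq k})_{/\Str}$. In other words, it is the fiber of the map $T_k\Emb(U,U')\rightarrow\Str(U)$ which pulls back the structure. We define $\Emb^\theta$, $\Diff^\theta$ and the versions relative to the boundary by the same fibers. Let $G_k^\theta$ be the group of units of $\pi_0T_k\Emb^\theta(W,W)$.

The following is a version with tangential structure of Mezher's theorem \cite{Mezher}. The proof is based on Sullivan's Hasse principle for maps \cite{Sullivan}.

\begin{prop}\label{prop:finitestage}
For $k<\infty$ the group $G_k^\theta$ is residually finite and $\pi_1(T_k\Emb^\theta(W,W),\id)$ is finitely generated.
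\end{prop}
\begin{proof}
We have $\PSh(\Disc_{2n}^{\leq k})_{/\Str}\cong\PSh(\cC)$, where $\cC$ is the category of elements of $\Str$. Let $X\in\PSh(\cC)$ be the object defined by $W$. Its value on a union of $j$ discs fibers over $\Conf_j(W)$ with fiber $(\Omega B)^j$. So, all its values are simply-connected with finitely generated homotopy groups.

The object $X$ is a finite colimit of representables. Indeed, given $k+1$ disjoint closed subsets of a manifold $U$, every configuration of at most $k$ points misses one of them. So, $E_U^{\leq k}$ is the colimit of the punctured cube formed by the complements of their nonempty unions. Take the subsets to be parallel cocores of a handle of maximal index $j>0$. Each complement has fewer $j$-handles and no handles of higher index. By induction we reduce to disjoint unions of discs. For a union of more than $k$ discs we take the subsets to be components.

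Let $\iota\colon X\rightarrow\widehat{X}$ be the objectwise product of the $p$-completions. We claim that for a finite cell complex $Y\in\PSh(\cC)$ the map $\Map(Y,X)\rightarrow\Map(Y,\widehat{X})$ has the following properties:
\begin{itemize}
\item It is injective on $\pi_0$.
\item At every basepoint the homotopy groups of the source are finitely generated and nilpotent, and those of the target are their profinite completions.
\end{itemize}
We argue by induction on the cells. Let $Y'$ be obtained from $Y$ by attaching a $j$-cell at $u\in\cC$. The fibers of $\Map(Y',X)\rightarrow\Map(Y,X)$ are empty or equivalent to $\Omega^jX(u)$. Since $X(u)$ is simply-connected, at any basepoint of $\Map(Y',X)$ there is an exact sequence of groups
\[\dots\longrightarrow\pi_{j+1}X(u)\longrightarrow\pi_1\Map(Y',X)\longrightarrow\pi_1\Map(Y,X)\longrightarrow\pi_jX(u)\]
in which $\pi_{j+1}X(u)$ has central image. The cokernel of the last map is the set of components of $\Map(Y',X)$ lying over the given component of $\Map(Y,X)$. The same holds for $\widehat{X}$. Profinite completion is exact on finitely generated nilpotent groups, and such groups inject into their completions. This proves the claim. As $X$ is a retract of a finite cell complex, $\pi_1\Map(X,X)$ is finitely generated and $\pi_0\Map(X,X)\rightarrow\pi_0\Map(X,\widehat{X})$ is injective.

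Postnikov truncations of the Bousfield--Kan towers \cite{BK} present $\widehat{X}$ as the limit of a tower of presheaves $X_s$ with $\pi$-finite values. The spaces $\Map(X,X_s)$ are $\pi$-finite, so
\[\pi_0\Map(X,\widehat{X})\cong\lim_s\pi_0\Map(X,X_s).\]
The group $G_k^\theta$ acts on the finite sets $\pi_0\Map(X,X_s)$ by precomposition. An element $h\in\fr(G_k^\theta)$ acts trivially on all of them. So, $\iota\circ h\sim\iota$, and hence $h=1$.
\end{proof}

\subsection{The disc}

We say that a tower of sets $(A_k)$ is \defterm{pro-finite} if for every $k$ the image of $A_l\rightarrow A_k$ is finite for $l$ large enough. A pro-finite tower of groups has vanishing $\lim^1$ and a residually finite limit.

Let $\bE_m$ be the little $m$-discs operad and $\Map_{\leq k}(\bE_m,\bE_m)$ the derived mapping space of its truncation to arities $\leq k$, based at the identity. We use the following results, in which $m\geq 3$.
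\begin{enumerate}
\item The fiber of $T_k\Emb_\partial(D^m,D^m)\rightarrow T_1\Emb_\partial(D^m,D^m)\cong\Omega^m\rO(m)$ is $\Omega^{m+1}\Map_{\leq k}(\bE_m,\bE_m)$, compatibly in $k$ \cite{BW18,DT}.
\item For $i\geq 1$ the groups $\pi_i\Map_{\leq k}(\bE_m,\bE_m)$ are finitely generated, and the limit over $k$ of their rationalizations is $\pi_i\Aut(\bE_m^\Q)$, see \cite{FTW} and \cite[Sections 7 and 8]{KK}.
\item For $i\geq 1$ the group $\pi_i\Aut(\bE_m^\Q)$ is the homology of Kontsevich's graph complex $\mathrm{GC}_m^2$ in degree $i$ \cite{FTW}. This homology is the sum of a one-loop part and the homology of the complex of connected graphs with all valences at least three. A graph with $r$ loops and $v$ vertices has degree $(m-1)r-v+1$.
\end{enumerate}

One-loop graphs have degree at most $m-1$. If all valences are at least three, then $r\geq 2$ and $v\leq 2r-2$, so the degree is at least $(m-3)r+3\geq 2m-3$. Thus, for $m\geq 6$ the groups in (3) vanish for $i=m+1$ and $i=m+2$. A tower of finite-dimensional vector spaces with zero limit is pro-zero. So, by (2) the towers $\pi_i\Map_{\leq k}(\bE_m,\bE_m)$ are pro-finite for these two values of $i$.

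\begin{prop}\label{prop:disc}
The group of units of $\pi_0T_\infty\Emb^\theta_\partial(D,D)$ is residually finite.
\end{prop}
\begin{proof}
By (1) there are compatible fiber sequences
\[\Omega^{2n+1}\Map_{\leq k}(\bE_{2n},\bE_{2n})\longrightarrow T_k\Emb^\theta_\partial(D,D)\longrightarrow T_1\Emb_\partial^\theta(D,D)\cong\Omega^{2n+1}B.\]
Since $2n\geq 6$, the towers of $\pi_0$ and $\pi_1$ of the fiber are pro-finite. By \eqref{eq:Bfinite} the base has finite $\pi_0$ and $\pi_1$. Therefore, the tower $\pi_1T_k\Emb^\theta_\partial(D,D)$ and the tower of groups of units of $\pi_0T_k\Emb^\theta_\partial(D,D)$ are pro-finite. The claim follows from the Milnor sequence.
\end{proof}

\begin{remark}
This is where the tangential structure is needed. Without it the base would be $\Omega^{2n}\rO(2n)$, whose fundamental group is infinite.
\end{remark}

\subsection{The limit of the tower}

\begin{thm}\label{thm:limit}
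The group $G^\theta_\infty$ is residually finite.
\end{thm}
\begin{proof}
By Proposition \ref{prop:finitestage} it is enough to show that the kernel
\[\Lambda={\lim_k}^1\,\pi_1T_k\Emb^\theta(W,W)\]
of $G_\infty^\theta\rightarrow\lim_kG_k^\theta$ vanishes. The groups in this tower are abelian and finitely generated. As $\lim^1$ is right exact and vanishes on towers of finite groups, $\Lambda$ is divisible. We will show that it is also residually finite.

The manifold $W^\circ$ has handle dimension $n\leq 2n-3$. So, the connectivity of $\Emb(W^\circ,W)\rightarrow T_k\Emb(W^\circ,W)$ tends to infinity with $k$ \cite{GW}. Under the same hypothesis the isotopy extension theorem holds for $T_\infty$ \cite[Theorem 6.1]{KnK}. Taking fibers over the fiber sequence $\Str_\partial(D)\rightarrow\Str(W)\rightarrow\Str(W^\circ)$, we obtain a map of fiber sequences
\[
\xymatrix{
\Diff^\theta_\partial(D) \ar[r] \ar[d] & \Diff^\theta(W) \ar[r] \ar[d] & \Emb^\theta(W^\circ,W) \ar^{\sim}[d] \\
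T_\infty\Emb^\theta_\partial(D,D) \ar[r] & T_\infty\Emb^\theta(W,W) \ar[r] & T_\infty\Emb^\theta(W^\circ,W).
}
\]
The left square consists of maps of monoids, the horizontal ones being given by extension by the identity.

Let $H$ be the group of units of $\pi_0T_\infty\Emb^\theta_\partial(D,D)$. By the diagram, every element of this monoid which maps to the identity of $W$ comes from the kernel of $\pi_0\Diff_\partial^\theta(D)\rightarrow G^\theta$. This kernel is finite. Indeed, the image of $\pi_1\Str_\partial(D)=\Z$ has finite index in $\pi_0\Diff^\theta_\partial(D)$, and this copy of $\Z$ injects into $G^\theta$. So, $H\rightarrow G_\infty^\theta$ has finite kernel, and its image is residually finite by Proposition \ref{prop:disc}.

It remains to see that $\Lambda$ lies in this image. An element $h\in\Lambda$ restricts to the class of the inclusion in $\pi_0T_k\Emb^\theta(W^\circ,W)$ for all finite $k$. By the connectivity estimate it does so for $k=\infty$ as well. Hence $h$ and $h^{-1}$ lift to elements $x$ and $y$ of $\pi_0T_\infty\Emb^\theta_\partial(D,D)$. The products $xy$ and $yx$ map to the identity of $W$, so they come from diffeomorphisms and are invertible. Thus, $x\in H$.

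A divisible group has no nontrivial finite quotients, so $\Lambda=0$.
\end{proof}

\begin{thm}\label{thm:milnor}
Let $M$ be a connected oriented manifold of dimension $2n+1$, where $n\geq 3$ is odd, and let $\Sigma\in\bp_{2n+2}$. Then $E_{M\#\Sigma}\cong E_M$.
\end{thm}
\begin{proof}
Let $\psi$ be a diffeomorphism of $W$ supported in $D$ which corresponds to $\Sigma$. By Theorem \ref{thm:KKM}(2) and Proposition \ref{prop:residual} its class lifts to $\fr(G^\theta)$. By Theorem \ref{thm:limit} the lift maps to the identity of $G^\theta_\infty$. Forgetting the $\theta$-structure, we see that $\psi$ induces the identity element of $\pi_0\Aut(E_W)$.

We conclude as in \cite{KKM}. Embed the boundary connected sum $M_0=\natural^g(S^n\times D^{n+1})$ into a disc in $M$ and let $M_1$ be the closure of its complement. Then $\partial M_0=W$, $M=M_0\cup_{\id}M_1$ and $M\#\Sigma\cong M_0\cup_\psi M_1$. The claim follows from Theorem \ref{thm:KKM}(1).
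\end{proof}

\section{Classification}

In this section we combine the previous results with surgery theory.

\begin{cor}\label{cor:rigidity}
Let $N$ be a closed connected manifold of dimension $d\geq 5$ with fundamental group $\pi$ and orientation character $w$, and suppose $\mathrm{Wh}(\pi)=0$. Assume that either $L_{d+1}(\Z[\pi],w)=0$, or $d$ is odd and $\Kerv\colon L_{d+1}(\Z[\pi],w)\rightarrow\Z/2$ is injective. If a homotopy equivalence $f\colon M\rightarrow N$ from a closed manifold extends to an equivalence $E_M^{\leq 3}\cong E_N^{\leq 3}$, then it is homotopic to a diffeomorphism.
\end{cor}
\begin{proof}
The normal cobordism from Theorem \ref{thm:kervaire} has vanishing surgery obstruction. So, it is normally bordant relative to the boundary to an h-cobordism over $N\times[0,1]$, and we conclude by the s-cobordism theorem.
\end{proof}

\begin{example}\label{ex:groups}
By \cite[Theorem 13A.1]{Wall} the hypotheses hold in the following cases:
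\begin{itemize}
\item $N$ is simply-connected and $d\not\equiv 3\pmod 4$.
\item $N$ is non-orientable, $\pi=\Z/2$ and $d\geq 5$ is arbitrary.
\item $N$ is orientable, $\pi=\Z/2$ and $d\equiv 0,1\pmod 4$.
\end{itemize}
\end{example}

\begin{thm}\label{thm:classification}
Let $M$ and $N$ be closed simply-connected manifolds of dimension $d\geq 5$, and let $3\leq k\leq\infty$.
\begin{enumerate}
\item If $d\not\equiv 3\pmod 4$, a homotopy equivalence $M\rightarrow N$ extends to an equivalence $E_M^{\leq k}\cong E_N^{\leq k}$ if, and only if, it is homotopic to a diffeomorphism.
\item If $d\equiv 3\pmod 4$, then $E_M^{\leq k}\cong E_N^{\leq k}$ if, and only if, $M$ is diffeomorphic to $N\#\Sigma$ for some $\Sigma\in\bp_{d+1}$.
\end{enumerate}
\end{thm}
\begin{proof}
A diffeomorphism induces an equivalence of presheaves, and an equivalence of presheaves restricts to all lower truncations. So, the first statement follows from Corollary \ref{cor:rigidity}, and the ``if'' direction of the second follows from Theorem \ref{thm:milnor}.

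For the remaining direction let $F\colon Z\rightarrow N\times[0,1]$ be the normal cobordism from Theorem \ref{thm:kervaire}, and let $s\in L_{d+1}(\Z)\cong\Z$ be its surgery obstruction. Choose a parallelizable $(d+1)$-manifold of signature $-8s$ whose boundary is a homotopy sphere $\Sigma$ \cite{KM}. Its boundary connected sum with $Z$ along the end $N$ is a normal cobordism from $M$ to $N\#\Sigma$ with vanishing surgery obstruction. Surgery turns it into an h-cobordism, so $M$ is diffeomorphic to $N\#\Sigma$.
\end{proof}

\end{document}
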